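\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\mathsf{w}}

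\begin{document}

\title{$p$-adic $L$-functions for Finite Slope Families of Automorphic Forms on $GL(n)$ over CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct standard $p$-adic $L$-functions for cohomological cuspidal representations of $GL(n)$ over a CM field, for every $n\geq 2$ and every totally indefinite signature. The representations must have regular weight and a non-critical refinement at a split prime $p$. They need not be ordinary, and they need not satisfy any self-duality. The functions have all the cyclotomic and anticyclotomic variables, and they vary analytically in finite slope families, in particular over eigenvarieties of unitary groups. The proof compares two Rankin--Selberg pairings against one Hida family of Eisenstein classes, and computes one of the two with Katz's $p$-adic $L$-function.
\end{abstract}

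\tableofcontents

\section{Introduction}

This paper constructs standard $p$-adic $L$-functions for automorphic forms on $GL(n)$ over a CM field, and for $p$-adic families of such forms, without assuming that the forms are ordinary. The problem goes back to Eischen \cite{E}, whose differential operators were meant as a step toward several-variable $p$-adic $L$-functions for overconvergent families on unitary groups. For ordinary families, that program was completed by Eischen, Harris, Li, and Skinner \cite{EHLS}.

Our main results, Theorems \ref{family} and \ref{single}, lift three restrictions on the known constructions:
\begin{enumerate}
\item In indefinite signature, \cite{EHLS} and its extension by Marcil \cite{Mar} require ordinarity with respect to a parabolic subgroup. We allow any non-critical refinement of finite slope.
\item Representations coming from unitary groups are conjugate self-dual. We assume no self-duality. To our knowledge, representations of general type had been reached only for $GL(2)$ (see \cite{BW2}) and for $GL(3)$ over $\Q$, by Loeffler and Williams \cite{LW} and, in finite slope, by Dimitrakopoulou and Rockwood \cite{DR}. For $n\geq3$ our result appears to be new even in the ordinary case.
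\item In higher rank, standard $p$-adic $L$-functions over finite slope families were known for forms with a Shalika model \cite{BDW}. We obtain them for the families on unitary groups that motivated \cite{E}, in every rank (Corollary \ref{unitary}).
\end{enumerate}
In outline, given a family $\pi_x$ and a signature $(a,n-a)$, we construct an analytic function $\LL(x,\chi)$ of the point $x$ and of a $p$-adic Hecke character $\chi$. Its growth in $\chi$ is governed by the slope, and at every critical pair of that signature
\[
\LL(x,\chi)=(\text{ratio of CM periods})\cdot\frac{L^*(\pi_x,\chi)}{L^*(\pi_x,\chi^0_x)}.
\]
Here $L^*$ is the critical value with the modified Euler factors predicted by Coates and Perrin-Riou \cite{CPR}, and one reference value $L^*(\pi_x,\chi_x^0)$ serves as the period.

We do not treat irregular weights, critical refinements, or signatures that are definite at some place. We also make no claim about an optimal integral normalization of the period.

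\subsection{Motivation}

The doubling method produces a family of nearly holomorphic Eisenstein series whose degree is unbounded. The ordinary projector disposes of this difficulty, but a finite slope projector does not easily do so. We work instead in Betti cohomology, where finite slope classes are well understood.

The Rankin--Selberg integral of a cusp form $\pi$ on $GL(n)$ against the Eisenstein series on $GL(n-1)$ induced from characters $\chi_1,\dots,\chi_{n-1}$ represents $\prod_jL(\pi\otimes\chi_j)$. Mahnkopf \cite{Mah} and Grobner and Harris \cite{GH} used such factorizations to study rationality. Existing Rankin--Selberg $p$-adic $L$-functions \cite{J,LS} twist all the factors by the same character, so they see only the product. (See \cite{Liu} for $GL(n)\times GL(n)$.) To isolate one factor, we let the $\chi_j$ vary independently in a Hida family of Eisenstein classes. We construct this family abstractly, so it is known only up to an unknown factor.

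Two observations remove that factor. First, it does not depend on $\pi$, and neither does the archimedean integral. Both cancel when we compare $\pi$ with a representation of the same weight induced from a Hecke character, whose $L$-values are interpolated by Katz's $p$-adic $L$-function. This gives the desired function, but with a denominator. Second, the denominator does not depend on $\pi$ either. Applying the construction to the finite order twists of $\pi$ therefore translates the denominator, and the translates have no common zero.

Several ingredients have precedents. Comparison with a simpler representation of the same weight is used by Chen \cite{Ch} for rationality, and in \cite{LW} to identify an archimedean factor. Hida \cite{Hi90} removed a denominator from the symmetric square $p$-adic $L$-function by comparing different constructions. Interpolation of branching laws on an open orbit appears in \cite{LRZ,Di}. The idea of reading off the Euler factor at $p$ from the local identity of \cite{LLSS} is due to Liu and Sun \cite{LS}.

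\subsection{Organization of the paper}

Sections \ref{critical} and \ref{oc} contain background on critical values, Katz's theorem, and overconvergent cohomology, together with the CM family used for comparison. In Section \ref{eis} we construct the Eisenstein family. In Section \ref{pairing} we pair it with a finite slope family, compute the classical values of the pairing, and bound its growth. The main theorems are stated and proved in Section \ref{main}. Section \ref{apps} applies them to unitary groups and to the nonvanishing of central values.

\subsection{Notation}

Fix $n\geq2$ and a CM field $F$ of degree $2d$, with maximal totally real subfield $F^+$. Fix an odd prime $p$, unramified in $F$, such that every prime of $F^+$ above $p$ splits in $F$. Fix an isomorphism $\C\cong\C_p$, and normalize $v_p(p)=1$. Each embedding $\sigma:F\to\C$ then induces a place $w\mid p$, and we write $\sigma\mid w$. Put $\OO_p=\OO_F\otimes\Z_p$ and $F_p=F\otimes\Q_p$. Fix a nontrivial character $\psi$ of $\A_F/F$. The letter $E$ denotes a finite extension of $\Q_p$, enlarged whenever necessary.

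Let $\Gamma$ be the ray class group of $F$ modulo $p^\infty$. Its character variety $\X$ is a finite union of open polydiscs, and bounded analytic functions on $\X$ are the same as measures on $\Gamma$. Hecke characters are always unramified outside $p$. Such a character has \emph{type} $k=(k_\sigma)$, with $k_\sigma\in\Z$, if $\chi_\infty(z)=\prod\sigma(z)^{k_\sigma}$. The types that occur are exactly the \emph{pure} ones, for which $k_\sigma+k_{\bar\sigma}$ is independent of $\sigma$. We identify $\chi$ with its $p$-adic avatar $\hat\chi\in\X$, whose component at $w$ is
\[
\hat\chi_w(u)=\chi_w(u)\prod_{\sigma\mid w}\sigma(u)^{k_\sigma}.
\]
The avatar of the idele norm is denoted by $\varepsilon$.

A subset of $\X$, or of a power of $\X$, is \emph{dense} if no nonzero bounded analytic function vanishes on it. The characters of any fixed pure type are dense. A property holds \emph{generically} if it holds off the zero set of a bounded analytic function that is not a zero divisor. Imposing finitely many generic conditions on a dense set leaves a dense set.

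For a tuple $m=(m_w)_{w\mid p}$ of positive integers, let $\X[m]$ be the affinoid of characters that send each $1+p^{m_w}\OO_w$ into $1+p\OO_{\C_p}$. An analytic function $f$ on $\X$ has \emph{order} $h=(h_w)$ if
\[
\sup_{\X[m]}|f|=O\bigl(p^{\sum_w h_wm_w}\bigr).
\]
This is the usual growth condition $O(\log^h)$. We use the same term on $S\times\X$, for an affinoid $S$, when the bound is uniform on $S$.

In $GL_r$, let $T$ be the diagonal torus, $\bar B$ the lower triangular Borel subgroup, and $N$ the upper unipotent subgroup. Let $I\subset GL_r(\OO_p)$ be the upper Iwahori subgroup, $N_0=N(\OO_p)$, and
\[
T^+=\{t\in T(F_p):tN_0t^{-1}\subset N_0\}.
\]
Put $\rho_i=\frac{r+1}2-i$ and $\rho(t)=\prod|t_i|^{\rho_i}$. The algebraic representation $V_\lambda$ of highest weight $\lambda=(\lambda_{\sigma,i})$ is realized on regular functions with $v(bg)=\lambda(b)v(g)$ for $b\in\bar B$. We write $G=GL_n$ and $H=GL_{n-1}$, embedded by $y\mapsto\diag(y,1)$. Objects attached to $H$ carry a prime.

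\section{Refined representations and their critical values}\label{critical}

In this section, we describe the values to be interpolated and recall the theorem of Katz.

\subsection{Weights and refinements}

Let $\pi$ be a cuspidal representation of $G(\A_F)$ that is cohomological with coefficients in $V_\lambda^\vee$. We call $\lambda$ the \emph{weight} of $\pi$. The integer $\wt=\lambda_{\sigma,i}+\lambda_{\bar\sigma,n+1-i}$ is independent of $\sigma$ and $i$. The component of $\pi$ at the place $\{\sigma,\bar\sigma\}$ is induced from the characters
\[
z^{\lambda_{\sigma,i}+\rho_i}\,\bar z^{\lambda_{\bar\sigma,n+1-i}-\rho_i}\qquad(1\le i\le n),
\]
so $\pi_\infty$ depends only on $\lambda$ \cite{Cl}. The weight is \emph{regular} if $\lambda_{\sigma,i}>\lambda_{\sigma,i+1}$ for all $\sigma$ and $i$.

For a smooth character $\nu=(\nu_{w,i})$ of $T(F_p)$, put $\delta^{\sm}=\nu\rho^{-1}$. Let $I(\nu)$ be the space of smooth functions on $GL_r(F_p)$ with $f(bg)=\delta^{\sm}(b)f(g)$ for $b\in\bar B(F_p)$. Let $I(\nu)_0$ be the subspace of functions supported on $\bar B(F_p)I=\bar B(F_p)N_0$, and let $f_0\in I(\nu)_0$ be the function equal to $1$ on $N_0$.

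For an admissible representation $\mathcal V$ and $t\in T^+$, the operator $U_t=\sum_{u\in N_0/tN_0t^{-1}}ut$ acts on $\mathcal V^{N_0}$. By Casselman's canonical lifting and second adjointness, $j\mapsto j(f_0)$ is a bijection
\begin{equation}\label{adj}
\Hom_{GL_r(F_p)}(I(\nu),\mathcal V)\cong\{v\in\mathcal V^{N_0}:U_tv=\delta^{\sm}(t)v\text{ for all }t\in T^+\}.
\end{equation}
Both sides are isomorphic to the $\nu$-eigenspace of the normalized Jacquet module of $\mathcal V$.

A \emph{refinement} of $\pi$ is a character $\nu$ for which this space is nonzero when $\mathcal V=\pi_p$. It is \emph{simple} if it occurs only once in the Jacquet module. We put $\delta=\delta^{\sm}\lambda$, a continuous character of $T(F_p)$. Let $t_{w,i}$ be the matrix $\diag(p1_i,1_{n-i})$ at $w$. The refinement is \emph{ordinary} if $\delta$ takes unit values, and it has \emph{small slope} if
\begin{equation}\label{small}
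v_p(\delta(t_{w,i}))<\lambda_{\sigma,i}-\lambda_{\sigma,i+1}+1\qquad\text{for all }\sigma\mid w\text{ and }1\le i<n.
\end{equation}

\subsection{Critical values}

Put $s_0=(1-n)/2$.

\begin{defi}
A \emph{signature} is a tuple $a=(a_w)_{w\mid p}$ of integers with $1\le a_w\le n-1$ and $a_w+a_{\bar w}=n$. We write $a_\sigma=a_w$ for $\sigma\mid w$. A Hecke character $\chi$ of type $k$ \emph{has signature $a$ for $\lambda$} if
\begin{equation}\label{sig}
a_\sigma-\lambda_{\sigma,a_\sigma}\le k_\sigma\le a_\sigma-\lambda_{\sigma,a_\sigma+1}\qquad\text{for all }\sigma.
\end{equation}
\end{defi}

For such $\chi$, the point $s_0$ is critical for $L(s,\pi\otimes\chi)$. When $F$ is imaginary quadratic, every critical twist has a signature, apart from those in the two unbounded ranges corresponding to $a_w\in\{0,n\}$. When $\pi$ comes from a unitary group, these are the values that the doubling method reaches in signature $(a_\sigma,n-a_\sigma)$. Define
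\begin{equation}\label{Lstar}
L^*(\pi,\chi)=\Bigl[L_\infty(s,\pi\otimes\chi)\,L^{(p)}(s,\pi\otimes\chi)\prod_{w\mid p}\prod_{i\le a_w}\gamma(s,\nu_{w,i}\chi_w,\psi_w)^{-1}\Bigr]_{s=s_0}.
\end{equation}
Here $L^{(p)}$ is the Euler product over the finite places prime to $p$, and $\gamma$ is Tate's factor. The refinement and the signature are suppressed from the notation.

\begin{lem}\label{edge}
Let $\chi$ have signature $a$ and type $k$.
\begin{enumerate}
\item The function in \eqref{Lstar} is holomorphic at $s_0$, and it vanishes there if $L(s_0,\pi\otimes\chi)=0$.
\item If $k_\sigma+k_{\bar\sigma}\geq n+1-\wt$ and every $\nu_{w,i}\chi_w$ is ramified, then $L^*(\pi,\chi)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The generic representation $\pi_w$ is induced from Steinberg representations attached to segments. The characters in its Jacquet module are shuffles of these segments, each listed in decreasing order. So $\nu_{w,1},\dots,\nu_{w,a_w}$ is a union of initial parts of segments.

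The product of their $\gamma$-factors is the $\gamma$-factor of the corresponding sum of Steinberg representations, twisted by $\chi_w$. The $L$-factor of this sum is a subproduct of $L(s,\pi_w\otimes\chi_w)$. Hence $L(s,\pi_w\otimes\chi_w)^{-1}\prod_{i\le a_w}\gamma^{-1}$ is entire. Since $L(s,\pi\otimes\chi)$ is entire and $L_\infty$ is finite at $s_0$, this proves (1).

In (2), the $\gamma$-factors are $\epsilon$-factors and the local $L$-factors at $p$ are $1$. In the unitary normalization, $s_0$ corresponds to $s_0+(\wt+k_\sigma+k_{\bar\sigma})/2\geq1$. A cuspidal $L$-function does not vanish there \cite{JS76}.
\end{proof}

Suppose that $\lambda$ is regular. Fix one $\sigma$ in each conjugate pair, and put
\[
k_\sigma=a_\sigma+1-\lambda_{\sigma,a_\sigma},\qquad k_{\bar\sigma}=a_{\bar\sigma}-\lambda_{\bar\sigma,a_{\bar\sigma}+1}.
\]
This $k$ satisfies \eqref{sig}, and $k_\sigma+k_{\bar\sigma}=n+1-\wt$. We call it the \emph{edge type} of signature $a$. Each $\OO_w^\times$ has infinite image in $\Gamma$, so the ramification condition in Lemma \ref{edge} is generic among characters of a fixed type. Therefore
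\begin{equation}\label{nv}
L^*(\pi,\chi)\neq0\quad\text{for generic $\chi$ of edge type.}
\end{equation}

\subsection{Katz's $p$-adic $L$-function}\label{katzsec}

Choose a prime $q$, unramified in $F$, that splits completely in $\Q(\zeta_{2n},p^{1/n})$. Let $M$ be the compositum of $F$ with the subfield of degree $n$ of $\Q(\zeta_q)$, which is totally real. Then $M$ is a CM field, $M/F$ is cyclic of degree $n$, and every $w\mid p$ splits completely in $M$.

Label the places above $w$ as $w_1,\dots,w_n$, in such a way that $\overline{w_i}=(\bar w)_{n+1-i}$. For $\sigma\mid w$, let $\sigma_i$ be the extension of $\sigma$ that induces $w_i$. For a signature $a$, the set $\Psi=\{\sigma_i:i\le a_\sigma\}$ is a $p$-ordinary CM type of $M$.

\begin{thm}[Katz \cite{Ka}, Hida--Tilouine {\cite[Theorem II]{HT}}]\label{katz}
There are a bounded analytic function $\K$ on the character variety of $M$, and homomorphisms $\Omega_\infty$ and $\Omega_p$ from $\Z^{\Hom(M,\C)}$ to $\C^\times$ and $\C_p^\times$, with the following property. If $\varphi$ is a Hecke character of $M$ of type $l$, with $l_\varsigma\geq1$ and $l_{\bar\varsigma}\le0$ for all $\varsigma\in\Psi$, then
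\[
\frac{\K(\varphi)}{\Omega_p(l)}=\frac{L_\infty(0,\varphi)L^{(p)}(0,\varphi)}{\Omega_\infty(l)}\prod_{w\mid p}\prod_{i\le a_w}\gamma(0,\varphi_{w_i},\psi_w)^{-1}\in\bar\Q.
\]
The function $\K$ is defined over a finite extension of the completion of $\Q_p^{\mathrm{ur}}$.
\end{thm}

See \cite{HO} for a statement in terms of completed $L$-functions. The values of $\Omega_\infty$ and $\Omega_p$ are monomials in the complex and $p$-adic CM periods of $(M,\Psi)$, the number $2\pi i$, and algebraic numbers. Some references include a factor $\varphi_{w_i}(c)$ with $c$ fixed, or use another additive character. Such factors are absorbed by multiplying $\K$ by a Dirac measure.

For a type $k$ on $F$, we write $\Omega_\infty(k)$ and $\Omega_p(k)$ for the values on its pullback to $M$. We put $\omega=\Omega_p/\Omega_\infty$. These depend on $M$ and $a$, and not on any automorphic representation.

\section{Overconvergent cohomology and families}\label{oc}

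In this section, we attach cohomology classes to refined representations and to families of them. We then construct a family with complex multiplication.

\subsection{Coefficient modules}

For $r\in\{n-1,n\}$, put
\[
X_r(K)=GL_r(F)\backslash GL_r(\A_F)/K_\infty\R_{>0}K,\qquad b_r=\tfrac12dr(r-1),
\]
where $K_\infty$ is the standard maximal compact subgroup. For $r=n$, the tame level $K^p$ is the mirabolic subgroup of some level $\mathfrak n$ prime to $p$. For $r=n-1$, it is the maximal compact subgroup. We write $X_r=X_r(K^pI)$. When a level is not neat, we pass to a neat normal subgroup of $K^p$ and take invariants after inverting $p$.

Let $\delta:T(F_p)\to R^\times$ be a continuous character. A function $f:\bar B(F_p)I\to R$ with $f(bg)=\delta(b)f(g)$ is determined by its restriction to $N_0$. If $R$ is an affinoid algebra, let $\D_\delta$ be the continuous $R$-dual of the locally analytic such functions. If $R$ is an Iwasawa algebra or a ring of $p$-adic integers, let $\D^0_\delta\cong R[[N_0]]$ be the $R$-dual of the continuous ones.

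The monoid generated by $I$ and $T^+$ acts on these modules by $(g\zeta)(f)=\zeta(f(\,\cdot\,g^{-1}))$. This gives local systems on $X_r$ and operators $U_t$ on their cohomology. Given a system $\theta$ of spherical Hecke eigenvalues, an \emph{eigenclass} is a class $\Phi$ on which the spherical operators act by $\theta$ and such that $U_t\Phi=\Phi$ for all $t\in T^+$.

Suppose now that $\delta=\nu\rho^{-1}\lambda$ with $\lambda$ dominant. Put
\[
H^\bullet(V_\lambda^\vee)=\varinjlim_{K_p}H^\bullet(X_r(K^pK_p),V_\lambda^\vee),
\]
and define $H_c^\bullet(V_\lambda^\vee)$ in the same way. For $f\in I(\nu)_0$, a distribution $\zeta$ defines the element $v\mapsto\zeta(fv)$ of $V_\lambda^\vee$. So a class $\Phi$ with coefficients in $\D_\delta$ or $\D^0_\delta$ defines a classical class $\Phi[f]$.

\begin{lem}\label{spec}
If $U_t\Phi=\Phi$ for all $t\in T^+$, then $f\mapsto\Phi[f]$ extends to a $GL_r(F_p)$-equivariant map on $I(\nu)$.
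\end{lem}

\begin{proof}
The map is $I$-equivariant, and the definitions give
\[
(U_t\Phi)[f]=\sum_{u\in N_0/tN_0t^{-1}}ut\cdot\Phi\bigl[(t^{-1}u^{-1}f)|_{\bar B(F_p)I}\bigr].
\]
Taking $f=f_0$ shows that $U_t(\Phi[f_0])=\delta^{\sm}(t)\Phi[f_0]$. By \eqref{adj}, we have $\Phi[f_0]=j(f_0)$ for an equivariant map $j$. Taking $f=tf_0$ leaves only the trivial coset in the sum, so $\Phi[tf_0]=t\Phi[f_0]=j(tf_0)$. The $N_0$-translates of the functions $tf_0$ span $I(\nu)_0$, so $\Phi[f]=j(f)$ on that space.
\end{proof}

\subsection{Finite slope families}

Let $\pi$ have weight $\lambda$ and prime-to-$p$ conductor $\mathfrak n$. The generalized eigenspace of $\pi$ in $H_c^\bullet(V_\lambda^\vee)$ is cuspidal \cite{Cl,Fr,JS81}. It equals
\[
H^\bullet(\mathfrak g,K_\infty\R_{>0};\pi_\infty\otimes V_\lambda^\vee)\otimes\pi_p.
\]
The first factor vanishes below degree $b_n$ and is a line in degree $b_n$.

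A refinement $\nu$ is \emph{non-critical} if, in every degree, $\Phi\mapsto\Phi[f_0]$ is an isomorphism between two generalized eigenspaces: that of $\pi$ and $U_t=1$ in $H_c^\bullet(X_n,\D_\delta)$, and that of $\pi$ and $U_t=\delta^{\sm}(t)$ in $H_c^\bullet(V_\lambda^\vee)^{N_0}$. By the control theorem, refinements of small slope are non-critical. In particular, ordinary refinements are. See \cite[Proposition 4.3.10]{U} and \cite[Theorem 4.4]{BW}; the theorem is proved on the coefficient modules, so it allows either support condition and any nebentypus.

\begin{defi}\label{famdef}
A \emph{family} consists of a reduced affinoid $S=\operatorname{Sp}A$ over $E$, a system $\theta$ of $A$-valued spherical Hecke eigenvalues away from $p\mathfrak n$, a continuous character $\delta:T(F_p)\to A^\times$, a set $Z\subset S(\bar\Q_p)$, and a point $x_0\in Z$. We require the following.
\begin{enumerate}
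\item For $x\in Z$, the pair $(\theta_x,\delta_x)$ comes from a cohomological cuspidal representation $\pi_x$ of prime-to-$p$ conductor $\mathfrak n$, with a non-critical refinement $\nu_x$.
\item The point $x_0$ has a basis of affinoid neighborhoods in which $Z$ is Zariski dense.
\item Either $S$ is a point or $\nu_{x_0}$ is simple.
\end{enumerate}
\end{defi}

To \emph{shrink} $S$ is to replace it by a neighborhood as in (2), and $Z$ by its intersection with that neighborhood. We assume that $x_0$ is defined over $E$ and that $Z$ is Zariski dense in $S$. The derivative of $\delta$ gives elements $\lambda_{\sigma,i}\in A$ that interpolate the weights $\lambda_x$ of the $\pi_x$.

\begin{prop}\label{class}
After shrinking $S$, there is an eigenclass $\Phi\in H_c^{b_n}(X_n,\D_\delta)$ such that $\Phi_x[f_0]\neq0$ for all $x\in Z$.
\end{prop}

\begin{proof}
If $S$ is a point, this follows from non-criticality. Otherwise we use slope decompositions \cite{U,Han,BW}. After shrinking, the slope zero part of the complex computing $H_c^\bullet(X_n,\D_\delta)$ is a perfect complex of $A$-modules, and its formation commutes with specialization. The Hecke operators act on it through a finite $A$-algebra.

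After shrinking again, the eigenvalues at $x_0$ cut out a direct summand $C$. The idempotent defining $C$ is a polynomial over $A$ in the Hecke operators. Its value on the eigenvalues at $x\in Z$ is $0$ or $1$, and so by continuity it is $1$ near $x_0$. Thus we may assume that the eigenvalues of each $x\in Z$ occur in the fiber of $C$ at $x$.

The fiber at $x_0$ has no cohomology below degree $b_n$ and has a line in degree $b_n$, because $\nu_{x_0}$ is simple and non-critical. So we may assume that $C$ is a complex of finite free modules that begins with $A$ in degree $b_n$. For each $x\in Z$, the fiber has nonzero cohomology in degree $b_n$. Hence the first differential vanishes on $Z$, and therefore on $S$.

It follows that $H^{b_n}(C)=A$, and that a generator $\Phi$ generates $H^{b_n}$ of every fiber. The Hecke operators act on $\Phi$ by elements of $A$ that take the required values on $Z$. So $\Phi$ is an eigenclass, and non-criticality gives $\Phi_x[f_0]\ne0$.
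\end{proof}

If $\eta\in\X$ has finite order, then the pairs $(\pi_x\otimes\eta,\nu_x\eta)$ form a family with the same weights and slopes. The cup product $\Phi\cup(\eta\circ\det)$ is an eigenclass for it as in Proposition \ref{class}.

\subsection{An auxiliary CM family}\label{cm}

\begin{lem}\label{chars}
Let $k(\lambda)$ be an affine function of $\lambda$ with integer coefficients, such that $k(\lambda_x)$ is a pure type on $F$ for all $x\in Z$. Let $\chi$ have type $k(\lambda_{x_0})$. After shrinking $S$, there is a continuous character $\Gamma\to A^\times$ that specializes to $\chi$ at $x_0$, and to a Hecke character of type $k(\lambda_x)$ at each $x\in Z$. The same holds for $M$ in place of $F$.
\end{lem}

\begin{proof}
Consider the homomorphism $1+p\OO_p\to A$ given by
\[
\phi(u)=\sum_\sigma\bigl(k_\sigma(\lambda)-k_\sigma(\lambda_{x_0})\bigr)\log\sigma(u).
\]
By purity, it kills the global units at each $x\in Z$. By density, it kills them on all of $S$. So it factors through an open subgroup of $\Gamma$, and it extends uniquely to a homomorphism $\Gamma\to A$ that vanishes at $x_0$. Shrink $S$ so that its values have norm at most $1/p$. Then $\hat\chi\exp(\phi)$ has the required properties.
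\end{proof}

Apply the lemma on $M$ to the type $l_{\sigma_i}=\lambda_{\sigma,i}+1-i$, which is pure. We obtain characters $\varphi_x$. Define $\tau_x$ by requiring that $\tau_x\otimes|\det|^{s_0}$ be the automorphic induction of $\varphi_x$ from $M$ to $F$ \cite{AC}.

The integers $l_{\sigma_1},\dots,l_{\sigma_n}$ are distinct, so $\tau_x$ is cuspidal. It has weight $\lambda_x$, and its prime-to-$p$ conductor is the discriminant of $M/F$. The characters $\varphi_{x,w_i}|\cdot|^{-s_0}$ form a refinement, and the components of the associated character $\delta$ are $\hat\varphi_{x,w_i}\varepsilon_w^{i-1}$. So this refinement is ordinary. It is simple, because the numbers $\varphi_{x,w_i}(p)$ have distinct valuations for fixed $w$. Thus the $\tau_x$ form a family over $S$.

If $\chi$ has signature $a$ and type $k$, then \eqref{sig} says that $\varphi_x\cdot(\chi\circ N_{M/F})$ lies in the range of Theorem \ref{katz}. Write $\K_a(x,\chi)$ for the value of $\K$ at this character. Then $\K_a$ is a bounded analytic function on $S\times\X$, and
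\begin{equation}\label{cmvalue}
\K_a(x,\chi)=\omega(l_x)\,\omega(k)\,L^*(\tau_x,\chi).
\end{equation}

\section{A Hida family of Eisenstein classes}\label{eis}

In this section, we interpolate the Borel Eisenstein classes on $H$, without attempting to normalize them.

Fix a signature $a$. Choose signatures $a^{(1)}=a,a^{(2)},\dots,a^{(n-1)}$ such that, for each $w$, the integers $a_w^{(j)}$ run through $1,\dots,n-1$. (Make the choice at one place in each conjugate pair.) Put $\Lambda=\OO_E[[\Gamma^{n-1}]]$, and write $\bchi=(\chi_1,\dots,\chi_{n-1})$ for a point of $\X^{n-1}$.

Define $\delta':T'(F_p)\to\Lambda^\times$ by declaring that its component of index $n-a_w^{(j)}$ at $w$ is
\[
\hat\chi_{j,w}\,\varepsilon_w^{-a_w^{(j)}}.
\]
Put $\xi_j=\chi_j|\cdot|^{-n/2}$. Let $\theta'$ be the system of Hecke eigenvalues away from $p$ with Satake parameters $\xi_j(\varpi_v)$. It takes values in $\Lambda$.

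\subsection{Classical Eisenstein classes}

We call $\bchi$ \emph{admissible for $\lambda$} if each $\chi_j$ has signature $a^{(j)}$ for $\lambda$. In that case $\delta'_{\bchi}=\nu'\rho'^{-1}\mu$, where
\begin{equation}\label{mu}
\nu'_{w,\,n-a_w^{(j)}}=\xi_{j,w},\qquad\mu_{\sigma,\,n-a^{(j)}_\sigma}=k_{j,\sigma}-a_\sigma^{(j)},
\end{equation}
and $k_j$ is the type of $\chi_j$. Condition \eqref{sig} becomes the interlacing condition
\begin{equation}\label{inter}
\lambda_{\sigma,i}\geq-\mu_{\sigma,n-i}\geq\lambda_{\sigma,i+1}\qquad(1\le i\le n-1).
\end{equation}
Let $\Pi$ be the representation of $H(\A_F)$ induced from the $\xi_j$, arranged so that their real exponents are in the closed positive chamber.

\begin{lem}\label{franke}
Let $\bchi$ be admissible. Then $\Pi$ embeds in the space of automorphic forms, and the generalized $\theta'_{\bchi}$-eigenspace of $H^{b_{n-1}}(V_\mu^\vee)$ is
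\[
H^{b_{n-1}}(\mathfrak h,K_\infty\R_{>0};\Pi_\infty\otimes V_\mu^\vee)\otimes\Pi_p.
\]
The first factor is a line.
\end{lem}

\begin{proof}
The cohomology is the relative Lie algebra cohomology of the space of automorphic forms \cite[Theorem 18]{Fr}. That space is a direct sum over cuspidal supports \cite{FS}. By \cite{JS81}, only the summand $\mathcal A_\xi$ with support $(\xi_j)$ contributes to the eigenspace.

By \eqref{sig}, the integers $k_{j,\sigma}$ are distinct for fixed $\sigma$, and the $k_{j,\bar\sigma}$ come in the opposite order. So no $\xi_i/\xi_j$ with $i\ne j$ is a power of the norm. Hence $(\xi_j)$ has trivial stabilizer in the Weyl group, and by \cite{MW} no Levi subgroup other than $T'$ has a discrete representation with this support. Franke's filtration \cite[Theorem 14]{Fr} therefore has a single step, and
\[
\mathcal A_\xi\cong\Ind(\xi\otimes\C[\mathfrak a]).
\]
Here $\C[\mathfrak a]$ is the space of polynomials on the split component of $T'$ modulo the center. The constant polynomials give $\Pi$.

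By \cite[III.3.3]{BoW}, the cohomology of this induced representation is the relative cohomology of the torus with coefficients in $\C[\mathfrak a]$, shifted by the length of the Weyl element that puts the exponents in dominant order. The orders at $\sigma$ and $\bar\sigma$ are opposite, so that length is $b_{n-1}$. In degree $b_{n-1}$ we thus get the translation invariant polynomials, which are the constants. Finally, the spherical vectors of $\Pi$ away from $p$ form a line.
\end{proof}

\subsection{Interpolation}

We use Hida's control theorem in the following form (\cite{Hi95}; see \cite[\S6]{KT} for complexes). The ordinary part of the complex computing $H^\bullet(X_{n-1},\D^0_{\delta'})[1/p]$ is perfect over $\Lambda[1/p]$, and its formation commutes with specialization. At an admissible $\bchi$, the map $\Phi\mapsto\Phi[f_0]$ identifies the cohomology of the fiber with the ordinary part of $H^\bullet(V_\mu^\vee)^{N_0'}$ of the corresponding nebentypus. (For our modules, both statements come from one fact: modulo the radical of $\Lambda$, a strictly contracting $t$ is topologically nilpotent on the augmentation ideal of $\Lambda[[N'_0]]$.)

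\begin{prop}\label{eisfam}
There are an eigenclass $\E\in H^{b_{n-1}}(X_{n-1},\D^0_{\delta'})[1/p]$ for $\theta'$ and a non-zero-divisor $D\in\Lambda$ such that $\E_{\bchi}[f_0]\ne0$ whenever $\bchi$ is admissible and $D(\bchi)\neq0$.
\end{prop}

\begin{proof}
The ring $\Lambda[1/p]$ is a finite product of Noetherian domains. Let $\mathcal H$ be the ordinary cohomology in degree $b_{n-1}$. The eigenclasses form the kernel $\mathcal H_0$ of a map $\mathcal H\to\mathcal H^{\oplus e}$ given by finitely many Hecke operators. By generic freeness, after inverting a non-zero-divisor $D$, the module $\mathcal H_0$ is projective and its fiber at each $\bchi$ is the space of eigenclasses in the specialization at $\bchi$.

Let $\bchi$ be admissible. The Jacquet module of $\Pi_w$ contains every permutation of the $\xi_{j,w}$. By \eqref{adj} and Lemma \ref{franke}, there is a classical eigenvector with the eigenvalues attached to $\theta'_{\bchi}$ and $\nu'$. It is ordinary, because $\delta'$ takes unit values. So it lifts to an eigenclass in the specialization at $\bchi$.

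The admissible points are dense, so $\mathcal H_0$ has positive rank on every component. Choose $\E\in\mathcal H_0$ that is generically nonzero on every component, and multiply $D$ by a further non-zero-divisor so that $\E$ vanishes nowhere off $D=0$. The control theorem then gives $\E_{\bchi}[f_0]\neq0$.
\end{proof}

The class $\E$ is fixed from now on. It does not depend on any representation of $G$.

\section{A $p$-adic Rankin--Selberg pairing}\label{pairing}

Throughout this section, fix a family and an eigenclass $\Phi$ as in Proposition \ref{class}.

\subsection{Construction of the pairing}

By \cite[Lemma 1.1]{LLSS}, there is an explicit pair $(z,z')\in G(\Z)\times H(\Z)$ such that
\[
\bar B\times\bar B'\times H\to G\times H,\qquad(b,b',y)\mapsto(bzy,\,b'z'y)
\]
is an open immersion. Its image is Zariski dense. So we can fix $y_0\in H(F_p)$ with $zy_0\in\bar B(F_p)I$ and $z'y_0\in\bar B'(F_p)I'$. Fix also a small compact open subgroup $J\subset I'$. Define a function $\F$ on $G(F_p)\times H(F_p)$ by
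\[
\F(bzy,\,b'z'y)=\delta(b)\,\delta'(b')\quad\text{for }y\in y_0J,
\]
and by $\F=0$ elsewhere.

The function $\F$ is right $J$-invariant, and it is supported on $\bar B(F_p)I\times\bar B'(F_p)I'$. For any affinoid $W\subset\X^{n-1}$, it is locally analytic on $N_0\times N_0'$ with values in $\OO(S\times W)$. Evaluation on $\F$ therefore gives a $J$-invariant bilinear map
\[
\D_\delta\times\D^0_{\delta'}\to\OO(S\times W).
\]

Let $Y=H(F)\backslash H(\A_F)/K_\infty K'^pJ$. This is an oriented manifold of dimension $d(n-1)^2=b_n+b_{n-1}$. It maps to $X_{n-1}$, and it maps properly to $X_n$. Pulling back $\Phi$ and $\E$, we define
\[
P=\int_Y\langle\Phi\cup\E,\F\rangle.
\]
This is compatible with enlarging $W$, so $P$ is an analytic function on $S\times\X^{n-1}$.

\subsection{Values at classical points}

For $f\in I(\nu)$, let $W_f$ be the Whittaker function given by the Jacquet integral against $\psi$. On $H$ we use $\psi^{-1}$. Let $\mathcal Z(s,f,f')$ be the local Rankin--Selberg integral of $W_f$ and $W_{f'}$. We need the following local identity, in which the place $w$ is suppressed.

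\begin{thm}[Li--Liu--Su--Sun {\cite[Theorem 1.6]{LLSS}}]\label{llss}
For $f\in I(\nu)$ and $f'\in I(\nu')$,
\[
\int_{H(F_w)}f(zy)f'(z'y)|\det y|^{s-\frac12}dy=\mathrm{sgn}\cdot\prod_{i+j\le n}\gamma(s,\nu_i\nu_j',\psi)\cdot\mathcal Z(s,f,f'),
\]
where $\mathrm{sgn}=\prod_{j<i,\ i+j\le n}(\nu_i\nu'_j)(-1)$. This holds for $(s,\nu,\nu')$ in a region of convergence, which meets every orbit under unramified twists in a nonempty open set.
\end{thm}

\begin{prop}\label{values}
There are numbers $c(x)\ne0$ for $x\in Z$, and numbers $e(\lambda,\bchi)$ that do not depend on the family, such that
\[
P(x,\bchi)=c(x)\,e(\lambda_x,\bchi)\prod_{j=1}^{n-1}L^*(\pi_x,\chi_j)
\]
whenever $x\in Z$ and $\bchi$ is admissible for $\lambda_x$. If $\lambda$ is regular, every $\chi_j$ has edge type, and $D(\bchi)\neq0$, then $e(\lambda,\bchi)\ne0$.
\end{prop}

\begin{proof}
We drop $x$ from the notation.

\emph{The test function.} Write $\F=\F^{\alg}\F^{\sm}$. Here $\F^{\alg}(bzy,b'z'y)=\lambda(b)\mu(b')$, and $\F^{\sm}\in I(\nu)_0\otimes I(\nu')_0$ is defined in the same way as $\F$, from the smooth parts of $\delta$ and $\delta'$.

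By \eqref{inter} and the branching law, $V_\lambda\otimes V_\mu$ contains a nonzero $H$-invariant vector. That vector cannot vanish on the dense orbit, so it is a multiple of $\F^{\alg}$. Thus $\F^{\alg}\in(V_\lambda\otimes V_\mu)^H$. It follows that $P(x,\bchi)$ is obtained by evaluating $\Phi[\cdot]\cup\E_{\bchi}[\cdot]$ on $\F^{\sm}$, contracting with $\F^{\alg}$, and integrating over $Y$.

\emph{The Whittaker functions.} By Lemma \ref{spec}, $\Phi[\cdot]$ comes from a nonzero equivariant map $I(\nu)\to\pi_p$. Fix a generator of the archimedean cohomology in degree $b_n$, written in the Whittaker model of $\pi_\infty$. It depends only on $\lambda$. Whittaker functionals on $I(\nu)$ are unique up to scalars. So $\Phi[f]$ is represented by cusp forms with Whittaker functions
\[
c_1\cdot W_\infty\otimes W^{\mathrm{new}}\otimes W_f.
\]
Here $W_\infty$ runs through the components of the generator, $W^{\mathrm{new}}$ is the essential vector away from $p$, and $c_1\neq0$ is independent of $f$.

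In the same way, Lemmas \ref{spec} and \ref{franke} show that $\E_{\bchi}[\cdot]$ comes from an equivariant map $j':I(\nu')\to\Pi_p$. By local uniqueness, $\E_{\bchi}[f']$ is represented by automorphic forms with Whittaker functions
\[
c_2(j')\cdot W'_\infty\otimes W^{\mathrm{sph}}\otimes W_{f'}.
\]
The number $c_2(j')$ is linear in $j'$ and may be zero. It has nothing to do with $\pi$.

\emph{The integral.} Cusp forms decay rapidly, so the cup product is computed by integrating the corresponding differential forms, as in \cite{Mah,GH}. This gives the values at $s=\frac12$ of global Rankin--Selberg integrals. These are entire, and they unfold to Euler products for $\operatorname{Re}s\gg0$.

At a finite place $v\nmid p$, the essential vector gives $\prod_jL(s,\pi_v\otimes\xi_{j,v})$ \cite{JPSS,Mat}. This holds up to an exponential factor that depends only on $\psi_v$ and the measures.

At $p$, we apply Theorem \ref{llss} to $\F^{\sm}$. The left side is $\operatorname{vol}(J)|\det y_0|^{s-1/2}$. The function $\F^{\sm}$ varies algebraically under unramified twists of $\nu$ and $\nu'$, so the identity extends meromorphically to all parameters. By \eqref{mu}, the local integral is therefore
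\[
\mathrm{sgn}\cdot\operatorname{vol}(J)|\det y_0|^{s-\frac12}\prod_j\prod_{w\mid p}\prod_{i\le a_w^{(j)}}\gamma(s,\nu_{w,i}\xi_{j,w},\psi_w)^{-1}.
\]
The sign is the product of a sign depending on $\nu$ and a sign depending on $\bchi$.

At infinity, we get $\prod_jL_\infty(s,\pi\otimes\xi_j)$ times an entire function. The value $e_\infty$ of this function at $\frac12$ is the archimedean modular symbol. It depends only on $\lambda$ and the types of the $\chi_j$.

Now $L(\frac12,\pi\otimes\xi_j)=L(s_0,\pi\otimes\chi_j)$, and by Lemma \ref{edge} we may put $s=\frac12$ factor by factor. This gives the formula. Up to signs and a fixed nonzero constant, $c(x)=c_1$ and $e(\lambda,\bchi)=c_2(j')e_\infty$.

\emph{Nonvanishing.} If all the $\chi_j$ have edge type, then the $\xi_j$ have the same real exponent. So $\Pi$ is irreducible and, up to twist, tempered. Sun's theorem \cite{Su} says that the archimedean modular symbol is nonzero for essentially tempered cohomological representations whose weights satisfy \eqref{inter}. Hence $e_\infty\ne0$.

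The Whittaker coefficient of the Eisenstein series is a product of local Jacquet integrals and of $\prod_{i<j}L(1,\xi_i/\xi_j)^{-1}$, with finitely many Euler factors removed \cite{Sh}. It is nonzero because the $\xi_j$ are distinct. If $D(\bchi)\neq0$, then $j'$ is nonzero and hence surjective. So $c_2(j')\ne0$.
\end{proof}

\subsection{Growth}

Put $h_w=v_p(\delta_{x_0}(t_{w,a_w}))$. After shrinking $S$, we may assume that the valuation of $\delta(t_{w,a_w})$ is constant on $S$.

\begin{prop}\label{growth}
As a function of $\chi_1$, the pairing $P$ has order $h$, uniformly for $x\in S$ and for $(\chi_2,\dots,\chi_{n-1})$ in any affinoid.
\end{prop}

\begin{proof}
On the support of $\F$, the character $\chi_1$ enters only through the factors $\hat\chi_{1,w}(b'_{n-a_w})$, where $b'_i$ is the $i$-th diagonal entry of $b'$ at $w$. We first find a formula for this entry.

For $(g,g')=(bzy,b'z'y)$ we have $gg'^{-1}=b\,zz'^{-1}b'^{-1}$. Consider the minors of $gg'^{-1}$ at $w$ formed from the first $a_w$ rows. Let $\Delta^+_w$ use the columns $n-a_w+1,\dots,n$, and let $\Delta_w^-$ use the columns $n-a_w,\dots,n-1$. Left multiplication by $b$ scales both by the same factor. Right multiplication by $b'^{-1}$ scales them by $\prod_{i>n-a_w}b_i'^{-1}$ and $\prod_{i\geq n-a_w}b_i'^{-1}$, respectively. Neither minor vanishes identically, so neither vanishes on the open orbit. Therefore
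\begin{equation}\label{minor}
b'_{n-a_w}=\text{constant}\cdot\Delta_w^+/\Delta_w^-.
\end{equation}

The support of $\F$ meets $I\times I'$ in a compact open set $\mathcal C$. Choose an integer $\ell$, independent of $\chi_1$, so large that:
\begin{enumerate}
\item $\mathcal C$ is a union of balls of radius $p^{-\ell}$;
\item on these balls, all factors of $\F$ other than those involving $\chi_1$ are analytic and uniformly bounded;
\item the $\Delta^\pm_w$ have valuation less than $\ell$ on $\mathcal C$.
\end{enumerate}
Call a function on $N_0$ \emph{$\ell$-analytic} if it is analytic on each ball of radius $p^{-\ell}$, and give such functions the Gauss norm. Let $\D^\circ\subset\D_\delta$ consist of the distributions of norm at most $1$ on $\ell$-analytic functions. For large $\ell$ this submodule is $I$-stable, and $\D^\circ[1/p]=\D_\delta$. After multiplying by a power of $p$, we may assume that $\Phi$ comes from cohomology with coefficients in $\D^\circ$, and that $\E$ is integral.

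Let $\chi_1\in\X[m]$, and put $t=\prod_wt_{w,a_w}^{m_w}$. Since $\Phi=U_t\Phi$, the class $\Phi$ also comes from cohomology with coefficients in $\sum_{\kappa\in I}\kappa t\D^\circ$. For $u\in N_0$, $\kappa\in I$ and $g'\in N'_0$, we have
\[
\F(ut^{-1}\kappa^{-1},g')=\delta(t)^{-1}\F(tut^{-1}\kappa^{-1},g'),\qquad|\delta(t)^{-1}|=p^{\sum h_wm_w}.
\]
So it suffices to show that $u\mapsto\F(tut^{-1}\kappa^{-1},g')$ is $\ell$-analytic, with norm bounded independently of $m$, $\chi_1$, $\kappa$ and $g'$.

The map $u\mapsto tut^{-1}\kappa^{-1}$ is polynomial with integral coefficients. By (1) and (2), it remains only to treat the factors involving $\chi_1$, on a ball whose image lies in $\mathcal C$. At $w$, write $u=u_1u_2$, with $u_1$ block diagonal and $u_2$ in the unipotent radical of the parabolic of type $(a_w,n-a_w)$. Then $tut^{-1}=u_1\cdot tu_2t^{-1}$.

Left multiplication by $u_1$ does not change $\Delta_w^\pm$. Conjugation by $t$ multiplies the off-diagonal block of $u_2$ by $p^{m_w}$. So on our ball, the $\Delta^\pm_w$ are polynomials that are constant modulo $p^{m_w+\ell}$. By (3) and \eqref{minor},
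\[
b'_{n-a_w}=\text{constant}\cdot(1+p^{m_w+1}\beta),
\]
where $\beta$ is analytic of norm at most $1$. The character $\hat\chi_{1,w}$ is analytic of norm $1$ on $1+p^{m_w}\OO_w$, by the definition of $\X[m]$. So $\hat\chi_{1,w}(b'_{n-a_w})$ is analytic of norm $1$ on the ball, as required.
\end{proof}

\section{The $p$-adic $L$-functions}\label{main}

We can now state and prove the main results. Recall that $\omega=\Omega_p/\Omega_\infty$ was defined in Section \ref{katzsec}.

\subsection{Interpolation in families}

Fix a family in which $\pi_{x_0}$ has regular weight, and fix a signature $a$. After shrinking $S$, every $\pi_x$ has regular weight. A \emph{reference character} is a continuous character $\chi^0:\Gamma\to A^\times$ such that $\chi^0_x$ has signature $a$ for $\lambda_x$ for all $x\in Z$, and $L^*(\pi_{x_0},\chi^0_{x_0})\neq0$. Reference characters exist after shrinking, by \eqref{nv} and Lemma \ref{chars}. Let $k^0_x$ be the type of $\chi_x^0$.

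\begin{thm}\label{family}
Let $\chi^0$ be a reference character, and put $h_w=v_p(\delta_{x_0}(t_{w,a_w}))$. After shrinking $S$, there is an analytic function $\LL$ of order $h$ on $S\times\X$, with coefficients in $\C_p$, that has the following property. For every $x\in Z$ we have $L^*(\pi_x,\chi_x^0)\ne0$, and
\[
\LL(x,\chi)=\omega(k-k^0_x)\,\frac{L^*(\pi_x,\chi)}{L^*(\pi_x,\chi^0_x)}
\]
for every Hecke character $\chi$ of signature $a$ for $\lambda_x$, where $k$ is the type of $\chi$.
\end{thm}

\begin{proof}
\emph{Step 1: the denominator.} Let $P^\tau$ be the pairing of Section \ref{pairing} for the CM family $\tau_x$ of Section \ref{cm}. For $j\geq2$, choose $\chi_j$ of the edge type of signature $a^{(j)}$ for $\lambda_{x_0}$. For a generic choice, $L^*(\tau_{x_0},\chi_j)\neq0$ for these $j$, and $D(\,\cdot\,,\chi_2,\dots,\chi_{n-1})$ is not a zero divisor. Use Lemma \ref{chars} to deform each $\chi_j$ to characters $\chi_{j,x}$ of edge type for $\lambda_x$. Put
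\[
B(x,\chi)=P^\tau(x;\chi,\chi_{2,x},\dots,\chi_{n-1,x}).
\]
The CM family is ordinary, so $B$ is bounded by Proposition \ref{growth}. It is defined over $E$. By Proposition \ref{values} and \eqref{nv}, we have $B(x_0,\chi)\neq0$ for generic $\chi$ of edge type. Hence $B(x_0,\cdot)$ is not a zero divisor.

\emph{Step 2: comparison with the CM family.} Let $\eta\in\X$ have finite order, and let $P^\eta$ be the pairing for the family $\pi_x\otimes\eta$. For $\chi\in\X$, put
\[
\bchi'=(\chi'_1,\dots,\chi'_{n-1})=(\eta^{-1}\chi,\chi_{2,x},\dots,\chi_{n-1,x}),
\]
and define
\[
B_\eta(x,\chi)=B(x,\eta^{-1}\chi),\qquad Q_\eta(x,\chi)=P^\eta(x,\bchi')\prod_{j=1}^{n-1}\K_{a^{(j)}}(x,\chi'_j).
\]
The functions $\K_{a^{(j)}}$ are bounded, so $Q_\eta$ has order $h$ by Proposition \ref{growth}.

Let $x\in Z$, and let $\chi$ have signature $a$ and type $k$. The representations $\pi_x\otimes\eta$ and $\tau_x$ have the same weight. So Proposition \ref{values} gives
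\begin{align*}
P^\eta(x,\bchi')&=c^\eta(x)\,e(\lambda_x,\bchi')\,L^*(\pi_x,\chi)\prod_{j\geq2}L^*(\pi_x,\eta\chi_{j,x}),\\
B_\eta(x,\chi)&=c^\tau(x)\,e(\lambda_x,\bchi')\prod_{j\geq1}L^*(\tau_x,\chi'_j),
\end{align*}
with the same factor $e(\lambda_x,\bchi')$. Multiply the first line by the product of the $\K_{a^{(j)}}$, and apply \eqref{cmvalue} for each signature $a^{(j)}$. We obtain
\begin{equation}\label{key}
Q_\eta(x,\chi)=u_\eta(x)\,B_\eta(x,\chi)\,\omega(k)L^*(\pi_x,\chi).
\end{equation}
Here $u_\eta(x)$ is independent of $\chi$, and it is a nonzero multiple of $\prod_{j\geq2}L^*(\pi_x,\eta\chi_{j,x})$. We have divided only by $c^\tau(x)$, so \eqref{key} holds even where $B_\eta$ vanishes.

\emph{Step 3: the translates of the denominator are coprime.} Let $\mathcal T$ be the set of finite order $\eta$ with
\[
u_\eta(x_0)\neq0\qquad\text{and}\qquad B_\eta(x_0,\chi^0_{x_0})\neq0.
\]
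The first condition is generic by \eqref{nv}, and the second by Step 1. So $\mathcal T$ is dense.

For any $\chi\in\X(\bar\Q_p)$, the bounded function $\eta\mapsto B(x_0,\eta^{-1}\chi)$ is nonzero, so it is nonzero at some $\eta\in\mathcal T$. Thus the functions $B_\eta(x_0,\cdot)$ with $\eta\in\mathcal T$ have no common zero. Every maximal ideal of $\OO_E[[\Gamma]]\otimes_{\OO_E}\bar\Q_p$ comes from a point of $\X(\bar\Q_p)$, so these functions generate the unit ideal. After enlarging $E$, we get $\eta_1,\dots,\eta_r\in\mathcal T$ and bounded functions $g_1,\dots,g_r$ on $\X$ with
\[
\sum_ig_i\,B_{\eta_i}(x_0,\cdot)=1.
\]

Put $G_0=\sum_ig_iB_{\eta_i}$. On each polydisc of $\X$, the function $G_0-1$ is a power series whose coefficients form a bounded subset of the maximal ideal of $x_0$ in $A$. That ideal is finitely generated. By the open mapping theorem, the coefficients are uniformly small on a small neighborhood of $x_0$. After shrinking $S$, we therefore have $|G_0-1|\le1/p$ on $S\times\X$. So $G_0$ has a bounded inverse.

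\emph{Step 4: the function $\LL$.} Put
\[
v_i(x)=Q_{\eta_i}(x,\chi_x^0)/B_{\eta_i}(x,\chi^0_x).
\]
By \eqref{key} and the definition of $\mathcal T$, the numerator and the denominator are nonzero at $x_0$. After shrinking, each $v_i$ is an invertible analytic function on $S$. For $x\in Z$, equation \eqref{key} gives
\[
v_i(x)=u_{\eta_i}(x)\,\omega(k^0_x)L^*(\pi_x,\chi^0_x).
\]
In particular $L^*(\pi_x,\chi_x^0)\neq0$. Define
\[
\LL=G_0^{-1}\sum_ig_i\,v_i^{-1}Q_{\eta_i}.
\]
This function has order $h$. For $x\in Z$ and $\chi$ of signature $a$, equation \eqref{key} gives
\[
v_i(x)^{-1}Q_{\eta_i}(x,\chi)=B_{\eta_i}(x,\chi)\,\omega(k-k^0_x)\frac{L^*(\pi_x,\chi)}{L^*(\pi_x,\chi^0_x)}.
\]
Multiplying by $g_i(\chi)$ and summing over $i$ proves the formula.
\end{proof}

\subsection{A single representation}

\begin{thm}\label{single}
Let $\pi$ be a cohomological cuspidal representation of $GL_n(\A_F)$ of regular weight, with a non-critical refinement. Let $a$ be a signature, and put $h_w=v_p(\delta(t_{w,a_w}))$. There are a period $\Omega_\pi\in\C^\times$ and an analytic function $\LL_\pi$ of order $h$ on $\X$ such that
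\[
\frac{\LL_\pi(\chi)}{\Omega_p(k)}=\frac{L^*(\pi,\chi)}{\Omega_\pi\,\Omega_\infty(k)}\in\bar\Q
\]
for every Hecke character $\chi$ of signature $a$, where $k$ is the type of $\chi$. If $h=0$, and in particular if the refinement is ordinary, then $\LL_\pi$ is a bounded measure on $\Gamma$.

The function $\LL_\pi$ is determined by these properties and by $\Omega_\pi$ if $h=0$. The same is true if $F$ is imaginary quadratic and the refinement has small slope.
\end{thm}

\begin{proof}
Apply Theorem \ref{family} with $S$ a point. Put $\Omega_\pi=L^*(\pi,\chi^0)/\Omega_\infty(k^0)$ and $\LL_\pi=\Omega_p(k^0)\LL$. This gives the interpolation formula and the growth.

If $h=0$, uniqueness follows from the density of the characters of one type. If $F$ is imaginary quadratic, then \eqref{sig} lets the two components of $k$ run independently through $\lambda_{\sigma,a_\sigma}-\lambda_{\sigma,a_\sigma+1}+1$ consecutive integers. This number exceeds $h_w$ by \eqref{small}. Uniqueness then follows from the two-variable form of the theorem of Amice--V\'elu and Vishik \cite{Lo}.

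It remains to prove algebraicity. (Closely related rationality results appear in \cite{GH,Ch}.) Given $\chi$, choose $\eta\in\mathcal T$ with $B_\eta(\chi)\neq0$, and use the notation of Step 2 above. The classical cohomology groups, their eigenspaces, and the vectors $\F^{\alg}$ and $\F^{\sm}$ are all defined over $\bar\Q$. By uniqueness of Whittaker functionals, the maps $\Phi[\cdot]$ attached to $\pi\otimes\eta$ and to $\tau$ each span a line. So each is a fixed multiple of a $\bar\Q$-rational map.

The proof of Proposition \ref{values} applies with any equivariant map $j'$ in place of $\E_{\bchi'}[\cdot]$. It shows that both pairings depend on $j'$ only through the common factor $c_2(j')$. So in the ratio $P^\eta(\bchi')/B_\eta(\chi)$ we may replace $\E_{\bchi'}[\cdot]$ by a $\bar\Q$-rational $j'$ with $c_2(j')\neq0$. Hence this ratio is algebraic up to a nonzero factor that is independent of $\chi$.

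By Theorem \ref{katz}, the product $\prod_j\K_{a^{(j)}}(\chi_j')$ lies in $\Omega_p(k)\bar\Q$ up to a nonzero factor that is independent of $\chi$. Now \eqref{key} shows that
\[
L^*(\pi,\chi)/\Omega_\infty(k)\in C_\eta\bar\Q,
\]
where $C_\eta\neq0$ does not depend on $\chi$. The same $\eta$ works for $\chi^0$, since $\eta\in\mathcal T$. So $\Omega_\pi\in C_\eta\bar\Q^\times$, and the claim follows.
\end{proof}

\section{Unitary groups and nonvanishing}\label{apps}

We conclude with two consequences. The first concerns the families that motivated \cite{E}. The signature $a$ selects a range of critical values, and it need not be the signature of the group that carries the family.

\begin{cor}\label{unitary}
Consider the reduced eigenvariety of a definite unitary group in $n$ variables for $F/F^+$. Let $x_0$ be a classical point of regular weight, with a simple refinement of small slope, whose Galois representation is absolutely irreducible. Then the base changes of the classical points of small slope near $x_0$ form a family, parametrized by an affinoid neighborhood $S$ of $x_0$ in the eigenvariety. Consequently, for every signature $a$, their standard $L$-values are interpolated by a function on $S\times\X$ as in Theorem \ref{family}.
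\end{cor}

\begin{proof}
The classical points of small slope accumulate at $x_0$, and the eigenvariety carries a Galois pseudocharacter \cite{BC,Che}. Near $x_0$, the pseudocharacter comes from a representation all of whose fibers are absolutely irreducible. So the base changes $\pi_x$ are cuspidal, and the characteristic polynomials of Frobenius elements give $\theta$.

The refinement at $w$ determines one at $\bar w$ by duality. The two have the same slopes in the opposite order, so \eqref{small} holds at both places. This gives $\delta$ and non-criticality.

Away from $p$, the local Galois representations at classical points are pure and correspond to the $\pi_{x,v}$ under local Langlands \cite{Ca}. In a family over a domain, all pure specializations have the same conductor \cite[Theorem 3.1]{Sa}. After shrinking, every irreducible component of $S$ passes through $x_0$, so the prime-to-$p$ conductor of $\pi_x$ is constant. Thus Definition \ref{famdef} is satisfied.
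\end{proof}

The proof uses only the accumulation of classical points and the properties of their Galois representations. It applies equally to an eigenvariety of an indefinite unitary group wherever these are available.

\begin{cor}
Let $\pi$ be an ordinary cohomological cuspidal representation of $GL_n(\A_F)$ of regular weight, and let $\chi$ have signature $a$. Then $L(s_0,\pi\otimes\chi\eta)\neq0$ for generic $\eta\in\X$ of finite order. This includes the case where $s_0$ is the central point.

If $s_0$ is the central point and $\chi|\cdot|$ also has signature $a$, then $L(s_0,\pi\otimes\chi\eta)\neq0$ for all but finitely many cyclotomic characters $\eta$ of finite order and $p$-power conductor.
\end{cor}

\begin{proof}
By \eqref{nv}, the bounded function $\LL_\pi$ is not a zero divisor. Together with Lemma \ref{edge}(1), this gives the first claim.

For the second, restrict $\LL_\pi$ to the characters $\chi\cdot(\eta\circ\varepsilon)$, where $\eta$ runs through the continuous characters of $\Z_p^\times$. These form finitely many discs. Each disc contains arbitrarily ramified finite order twists of $\chi|\cdot|$, and $\LL_\pi$ is nonzero at these by Lemma \ref{edge}(2). By Theorem \ref{katz} and the construction, $\LL_\pi$ is defined over a complete discretely valued field. The Weierstrass preparation theorem shows that it has finitely many zeros on each disc.
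\end{proof}

\end{document}
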